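\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
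\allowdisplaybreaks

\begin{document}

\begin{center}
{\Large Exchange of stability and asymptotic phase for vortex shedding\\ in plane Navier--Stokes flow past an obstacle}\\[12pt]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the time-periodic flows which arise by Hopf bifurcation from a steady Navier--Stokes flow past an obstacle in the plane. For a nondegenerate bifurcation at the first instability we prove exchange of stability: supercritical flows are orbitally asymptotically stable under perturbations of small energy, and subcritical flows are unstable. For algebraically localized perturbations the convergence holds with asymptotic phase and at an algebraic rate. The same nonlinear conclusions hold for spectrally stable periodic flows of any amplitude. There is no spectral gap, and the mean wake is a large perturbation of critical decay. We integrate the transport part of the Oseen operator separately and obtain resolvent estimates with an algebraic weight which are uniform up to the origin. They replace the center manifold reduction and control the nonlinear terms.
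\end{abstract}

\section{Introduction}

We study the stability of self-sustained oscillations in the plane flow of a viscous fluid past an obstacle. The velocity solves
\begin{equation}\label{NS}
u_t+u\cdot\nabla u+\nabla p=\nu\Delta u,\quad \dv u=0\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=0,\qquad u\to e_1\ \text{ as }|x|\to\infty,
\end{equation}
where $\Omega\subset\R^2$ is the exterior of a smooth Jordan curve and $1/\nu$ is proportional to the Reynolds number. The standard example is the circular cylinder. Near Reynolds number $47$ its steady wake gives way to a time-periodic flow, the B\'enard--von K\'arm\'an vortex street. Experiments and computations identify this transition as a supercritical Hopf bifurcation \cite{PMB,SL}.

Galdi \cite{GaldiHopf} proved that a branch of periodic solutions of \eqref{NS} does bifurcate under the usual spectral hypotheses. To our knowledge it has remained open whether these solutions are stable, even at the linear level. For the related problem of a spring-mounted body, the stability of the bifurcating solution is raised as the first open question in \cite{GaldiSpring}.

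Our aim is to answer the question for \eqref{NS}. Theorem \ref{thm:hopf} states that subcritical flows are unstable and that a supercritical flow $U$ attracts all solutions which start at a small $L^2$-distance from it. If the initial perturbation $v_0\in H^1$ satisfies $|x|^kv_0\in L^2$ for some $k>\frac12$, then there are $\gamma>0$ and an asymptotic phase $\tau_\infty$ with
\[
\|u(t)-U(t+\tau_\infty)\|_{H^1}=O(t^{-\gamma}).
\]
The nonlinear part of the argument, Theorem \ref{thm:general}, applies to periodic flows at any Reynolds number.

In bounded domains exchange of stability is classical \cite{Yudovich,JS,Iooss,CR}. The exterior problem differs in three ways. First, the essential spectrum of the linearization fills a parabolic region with vertex at the origin. The stable Floquet exponent predicted by the classical formula lies inside this region, and the center manifold theorem does not apply. Second, the trivial exponent $0$, which comes from time translation, is embedded as well. Third, the mean wake of a plane flow has amplitude $x_1^{-1/2}$ and width $x_1^{1/2}$. This is critical for the parabolic scaling, and the coefficient, given by the drag, is not small.

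We take the guiding idea from the work of Beyn and D\"oding \cite{BD} on modulated fronts in the Ginzburg--Landau equation. There, too, the essential spectrum touches the origin and hides a symmetry eigenvalue. They isolate the one weakly decaying spatial mode, which describes transport, and integrate it separately. This gives resolvent bounds up to the origin at the price of an algebraic weight. Spatial localization is then converted into temporal decay and an asymptotic phase. Their exponential trichotomies are not available here, because there is a continuum of weak modes and the pressure is nonlocal. We integrate the operator $\lambda+\partial_1$ by means of a stream function instead.

We mention the closest further results. Hopf bifurcation in three-dimensional flows on unbounded domains is treated in \cite{Babenko,SazonovHopf,MSU}. Spectral criteria for stability in three dimensions, where the wake decays faster, are given in \cite{SazonovLin,Neustupa} for steady flows and in \cite{SazonovPer} for periodic ones. In the plane, Maekawa \cite{Maekawa} proved stability of the steady flow at small Reynolds numbers, and van Baalen \cite{vB} studied the spatial asymptotics of periodic wakes. Exchange of stability without a spectral gap is known for reaction-diffusion models \cite{BKSS} and for viscous shocks \cite{SS}; nonlinear stability of periodic shocks is proved in \cite{BSZ}. We also use three familiar devices: Kato's passage from resolvent bounds to space-time estimates \cite{Kato}, a bounded monotone weight of the kind used by Alinhac \cite{Alinhac}, and Schonbek's Fourier splitting \cite{Schonbek}.

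Section \ref{sec2} contains the assumptions and the main results. In Section \ref{sec3} we prove the resolvent estimates and determine the Floquet exponents in the closed right half-plane along the Hopf branch. Section \ref{sec4} turns the resolvent bounds into estimates of the linear evolution. In Section \ref{sec5} we separate the phase from the perturbation. Section \ref{sec6} proves nonlinear stability and the algebraic rates. The far field of periodic flows is analyzed in Appendix \ref{appA}.

\section{Assumptions and main results}\label{sec2}

We scale lengths so that the obstacle lies in the unit disc $B_1$. Fields which vanish on $\partial\Omega$ are extended by zero. We write $(\dv G)_i=\sum_j\partial_jG_{ij}$, $\nabla^\perp=(-\partial_2,\partial_1)$ and
\[
L_O=\nu\Delta-\partial_1,\qquad B(u,v)=u\otimes v+v\otimes u .
\]
The sign $\doteq$ means equality in $\Omega$ up to a gradient. Let $\|\cdot\|$ and $(\cdot,\cdot)$ be the norm and inner product of $L^2$ in space. Let $H$ and $H^1_\sigma$ be the closures in $L^2$ and $H^1$ of the solenoidal test functions on $\Omega$. Spaces are complexified in spectral problems.

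We use two algebraic weights,
\[
\eta(x)=(1+|x|^2)^{1/2},\qquad w(x)=(x_1+x_2^2)^{-1/2}\,\mathbf 1_{\{x_1\ge1\}},
\]
and the space
\[
X=\{u\in L^6(\Omega):\ \nabla u\in L^2,\ wu\in L^2,\ \dv u=0,\ u|_{\partial\Omega}=0\}.
\]
If $J$ is a time interval or the circle $\T=\R/2\pi\mathbb Z$, we put
\[
\|u\|_J=\|u\|_{L^2(J\times\Omega)},\qquad [u]_J=\|\nabla u\|_J+\|wu\|_J+\|u\|_{L^6(\Omega;L^2(J))}.
\]
A function of $s\in\T$ has Fourier coefficients $u^{(n)}$, mean $\bar u=u^{(0)}$ and oscillating part $\tilde u=u-\bar u$.

We work with the class of flows from \cite{GaldiHopf}. Fix $q=\frac{18}{17}$ and let $X^{2,q}$ be the Banach space of fields with
\[
V\in L^{\frac{3q}{3-2q}},\quad V_2\in L^{\frac{2q}{2-q}},\quad \nabla V\in L^{\frac{3q}{3-q}},\quad \partial_1V,\ \nabla V_2,\ D^2V\in L^q .
\]
Let $\B$ consist of all $V=\bar V+\tilde V$ with $\bar V\in X^{2,q}$ and $\tilde V\in H^1(\T;H)\cap L^2(\T;H^2\cap H^1_\sigma)$. Sobolev's inequalities and the interpolation bound $\sum_{n\ne0}\|V^{(n)}\|_{H^{2/3}}\le C\|V\|_\B$ give
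\begin{equation}\label{embed}
\|\bar V\|_{L^{18/5}\cap L^\infty}+\|\bar V_2\|_{L^{9/4}}+\|\nabla\bar V\|+\big\|\sup\nolimits_s|\tilde V|\big\|_{L^2\cap L^6}\le C\|V\|_\B .
\end{equation}
A \emph{periodic flow} is a triple $(\nu,\omega,V)\in(0,\infty)^2\times\B$ such that $U(t)=e_1+V(\omega t)$ solves \eqref{NS}. It is \emph{steady} if $\tilde V=0$. We regard functions of $s=\omega t$ also as functions of $t$ with period $T=2\pi/\omega$, and a dot denotes $\partial_t=\omega\partial_s$.

Standard regularity theory for the Stokes system and for semilinear parabolic equations (\cite[Ch.~V]{GaldiBook}, \cite[Ch.~3]{Henry}) shows that a periodic flow satisfies $D^2\bar V\in L^2$ and $\tilde V\in C^\infty(\T;H^2)$. In particular, $\sup_s|V|$ is bounded and tends to zero at infinity, and $\sup_s|\nabla V|\in L^3$. For $v_0\in H$, problem \eqref{NS} with $u(0)=U(0)+v_0$ has a unique global solution with $u-U\in C([0,\infty);H)\cap L^2_\loc([0,\infty);H^1_\sigma)$.

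The linearization at a periodic flow and the associated Floquet operator are
\[
L(t)u=L_Ou-\dv B(V,u),\qquad \M=\omega\partial_s-L .
\]
Floquet exponents are defined modulo $i\omega$, so we consider the half strip
\[
\Sigma=\Sigma(\omega)=\{\lambda\in\C:\ \Re\lambda\ge0,\ |\Im\lambda|\le\omega/2\}.
\]
At $\lambda=0$ we must admit modes whose mean has infinite energy. We therefore set $X_\lambda=H^1_\sigma$ for $\lambda\ne0$, $X_0=X$, and
\[
\X_\lambda=\{u:\ \bar u\in X_\lambda,\ \tilde u\in L^2(\T;H^1_\sigma)\},\qquad \|u\|_\X=[u]_\T+\|\tilde u\|_\T .
\]
The space $\X_0$ is reflexive with this norm. By \eqref{embed} and $w\in L^{9/2}$, it contains every solenoidal element of $\B$ which vanishes on $\partial\Omega$. Note that $\M\dot U\doteq0$.

\begin{definition}\label{def:stable}
A nonsteady periodic flow is \emph{spectrally stable} if $(\lambda+\M)u\doteq c\,\dot U$ with $\lambda\in\Sigma$, $u\in\X_\lambda$ and $c\in\C$ implies $u\in\operatorname{span}(\dot U)$.
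\end{definition}

In other words, $0$ is the only Floquet exponent in $\Sigma$ with an eigenfunction, and it is algebraically simple.

\begin{theorem}\label{thm:general}
Let $U$ be a spectrally stable periodic flow. There are $\delta_0,C>0$ such that for every $v_0\in H$ with $\|v_0\|\le\delta_0$ the solution of \eqref{NS} with $u(0)=U(0)+v_0$ has the form
\[
u(t)=U(\tau(t))+v(t),\qquad \tau\in C^1([0,\infty)),\quad \tau(0)=0,
\]
with the following properties.
\begin{enumerate}
\item[(i)] $\sup_{t\ge0}\|v(t)\|+\|\nabla v\|_{(0,\infty)}+\|\dot\tau-1\|_{L^2(0,\infty)}\le C\|v_0\|$, and $\|v(t)\|\to0$ as $t\to\infty$.
\item[(ii)] For every $k>\frac12$ there are $\gamma,K>0$, independent of $v_0$, such that the following holds. If $\xi_0:=\|\eta^kv_0\|+\|\nabla v_0\|<\infty$ and $v_0\in H^1_\sigma$, then there is $\tau_\infty\in\R$ with
\begin{align*}
|\tau(t)-t-\tau_\infty|+\|u(t)-U(t+\tau_\infty)\|_{H^1}&\le K\xi_0(1+t)^{-\gamma},\\
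\|v(t)\|_{L^2(B_{t/8})}&\le K\xi_0(1+t)^{-\frac12-\gamma}.
\end{align*}
\end{enumerate}
The constants do not change if $U$ is shifted in time.
\end{theorem}

We turn to the bifurcation problem.

\begin{assumption}\label{A1}
For $\nu=\nu_0$ there is a steady flow $V_\star\in X^{2,q}$, and its linearization $L_\star$ has no nontrivial null vector in $X$.
\end{assumption}

\begin{assumption}\label{A2}
As an operator in $H$, $L_\star$ has algebraically simple eigenvalues $\pm i\omega_0$ with $\omega_0>0$, and no other eigenvalue with nonnegative real part.
\end{assumption}

Assumption \ref{A1} excludes null vectors in $X^{2,q}$. By \cite[Sec.~3]{GaldiHopf}, $V_\star$ then lies on an analytic branch $V_\star(\nu)\in X^{2,q}$ of steady flows. Moreover, $i\omega_0$ is an isolated eigenvalue and continues to a smooth curve $\mu(\nu)$ of simple eigenvalues.

\begin{assumption}\label{A3}
The crossing condition $\Re\mu'(\nu_0)\ne0$ holds.
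\end{assumption}

\begin{theorem}[Galdi {\cite[Sec.~4]{GaldiHopf}}]\label{thm:galdi}
Under Assumptions \ref{A1}--\ref{A3} there is an analytic curve $\eps\mapsto(\nu(\eps),\omega(\eps),V^\eps)\in(0,\infty)^2\times\B$ of periodic flows, defined near $\eps=0$. The functions $\nu$ and $\omega$ are even, and
\begin{gather*}
\nu(\eps)=\nu_0+\nu_2\eps^2+O(\eps^4),\qquad \omega(\eps)=\omega_0+\omega_2\eps^2+O(\eps^4),\\
V^\eps=V_\star+\eps Y_1+\eps^2Y_2+\eps^3Y_3+O(\eps^4),\qquad Y_1=\Re(e^{is}\varphi_0),
\end{gather*}
where $\varphi_0$ is an eigenfunction of $L_\star$ for $i\omega_0$.
\end{theorem}

The equations in \cite{GaldiHopf} are obtained from ours by a rotation and a rescaling of time.

\begin{assumption}\label{A4}
The bifurcation is nondegenerate, that is, $\beta:=\nu_2\,\Re\mu'(\nu_0)\ne0$.
\end{assumption}

We have $\Re\mu(\nu(\eps))=\beta\eps^2+O(\eps^4)$. Thus $\beta>0$ is the supercritical case, in which the periodic flows exist where the steady flow has become unstable. Our main result reads as follows.

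\begin{theorem}[Exchange of stability]\label{thm:hopf}
Let Assumptions \ref{A1}--\ref{A4} hold and let $\eps\ne0$ be sufficiently small.
\begin{enumerate}
\item[(i)] If $\beta>0$, the flow $V^\eps$ is spectrally stable and all conclusions of Theorem \ref{thm:general} hold for it.
\item[(ii)] If $\beta<0$, the flow $V^\eps$ has a real Floquet exponent $2|\beta|\eps^2+o(\eps^2)$ and is orbitally unstable: there are solutions starting arbitrarily close to its orbit in $L^2$ which leave a fixed $L^2$-neighborhood of the orbit.
\end{enumerate}
\end{theorem}

\begin{remark}
As in the existence theorem, the spectral assumptions on $V_\star$ are hypotheses. For the cylinder they are supported by computation \cite{SL}, and we do not verify them. We do not treat the degenerate case $\nu_2=0$. The number $\delta_0$ and the rate $\gamma$ depend on the flow, and we do not claim that $\gamma$ or the threshold $k>\frac12$ is optimal.
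\end{remark}

\section{Spectral analysis and resolvent estimates}\label{sec3}

Let $\vartheta:\R\to[0,1]$ be smooth with $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$ on $[2,\infty)$. The wake profile and its truncations are
\[
W(x)=\vartheta(x_1)\,x_1^{-1/2}e^{-x_2^2/(4\nu x_1)},\qquad W_R=\vartheta(x_1/R)\,W\quad(R\ge2).
\]
Uniformly in $R$ we have
\begin{equation}\label{Wbounds}
W_R\le W\le Cw,\qquad |\partial_1W_R|\le Cx_1^{-3/2},\qquad w^2\le x_1^{-1},\qquad \int_\R w^2\,dx_2\le\pi x_1^{-1/2}
\end{equation}
for $x_1\ge1$. Subtracting the time average from the equation of a periodic flow gives
\begin{equation}\label{Z}
\dot U\doteq\dv Z,\qquad Z=\nu\nabla\tilde V-\tilde V\otimes e_1-\big(V\otimes V-\overline{V\otimes V}\big)\in C^\infty(\T;L^2).
\end{equation}
The next lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{lem:far}
Let $\K\subset(0,\infty)^2\times\B$ be a compact set of periodic flows.
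\begin{enumerate}
\item[(i)] For every flow in $\K$ there is $a\in\R$ such that $Q=\sup_s|V-aWe_1|$ satisfies, uniformly on $\K$,
\[
|a|+\|Q\|_{L^3\cap L^6}\le C,\qquad \|Q\|_{L^3(|x|>r)}\to0\quad(r\to\infty).
\]
In particular, $\||V|u\|_J\le C[u]_J$ for every $J$.
\item[(ii)] For every periodic flow and every $k<1$ we have $\sup_s\|\eta^kZ(s)\|<\infty$.
\end{enumerate}
\end{lemma}

\subsection{The transport operator}

The first lemma describes the effect of the obstacle on the stream function and the pressure.

\begin{lemma}\label{lem:split}
Let $y\in L^2(\R^2)$ be solenoidal, $G\in L^2(\Omega)$ and $y\doteq\dv G$. Put $N=\|y\|+\|G\|$. There are $h\in H^1_\loc(\R^2)$ and $p\in L^2_\loc(\overline\Omega)$, linear in $(y,G)$, with
\[
y=\nabla^\perp h\ \text{ in }\R^2,\qquad y=\dv G-\nabla p\ \text{ in }\Omega .
\]
They split as $h=h_0+h_1$ in $\R^2$ and $p=p_0+p_1$ in $\{|x|>2\}$, where
\[
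\|h_0\|+\|p_0\|\le CN,\qquad |h_1|+|p_1|\le CN\eta^{-1},\qquad |\nabla h_1|\le CN\eta^{-2}.
\]
\end{lemma}

\begin{proof}
We may assume that the data are real. The functions $h$ and $p$ exist and are unique up to constants \cite[Ch.~III]{GaldiBook}. Extend $G$ by zero and set $h'=\Delta^{-1}\curl\dv G$ and $p_0=\Delta^{-1}\dv\dv G$. Then $\|h'\|+\|p_0\|\le CN$ and $\dv G=\nabla^\perp h'+\nabla p_0$. Hence $\nabla^\perp(h-h')+\nabla(p-p_0)=0$ for $|x|>1$. This says that $\Phi=(p-p_0)+i(h-h')$ is a holomorphic function of $z=x_1+ix_2$ there.

The mean value property with a smooth radial kernel gives
\[
|\Phi'(z)|\le C\big(\|y\|_{L^2(B_1(z))}+\|h'\|_{L^2(B_1(z))}\big),\qquad |z|\ge2 .
\]
The right side is at most $CN$ and tends to zero at infinity. So the Laurent series of $\Phi$ has no positive powers, and we fix the constants by $\Phi(\infty)=0$. The maximum principle for $z^2\Phi'$ yields $|\Phi'|\le CN|z|^{-2}$ and then $|\Phi|\le CN|z|^{-1}$ for $|z|\ge2$.

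Take $\zeta\in C_c^\infty(B_3)$ with $\zeta=1$ on $B_2$. Put $p_1=\Re\Phi$, $h_1=(1-\zeta)\Im\Phi$ and $h_0=(1-\zeta)h'+\zeta h$. Since $\|h\|_{L^2(B_3\setminus B_2)}+\|\nabla h\|\le CN$, Poincar\'e's inequality gives $\|\zeta h\|\le CN$.
\end{proof}

Write $\|u\|_{x_1}=\|u(x_1,\cdot)\|_{L^2(\R)}$. The inequality $\|f\|_{L^\infty(\R)}^2\le\|f\|_{L^2}\|f'\|_{L^2}$ implies
\begin{equation}\label{L6}
\|u\|_{L^6}^6\le\sup_{x_1}\|u\|_{x_1}^4\,\|\partial_2u\|^2,
\end{equation}
also for functions with values in a Hilbert space.

\begin{lemma}\label{lem:transport}
Let $\Re\lambda\ge0$, $|\lambda|\le1$, $u\in X_\lambda$, $G\in L^2$ and $(\lambda+\partial_1)u\doteq\dv G$. Put $N=\|G\|+\|\nabla u\|$. Then $\|u\|_{x_1}\to0$ as $x_1\to\pm\infty$, and for every $\delta>0$
\begin{equation}\label{transport}
|\lambda|\,\|u\|+\sup_{x_1}\|u\|_{x_1}\le CN,\qquad \|u\|_{L^6}+\|wu\|\le\delta N+C_\delta\|\nabla u\| .
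\end{equation}
\end{lemma}

\begin{proof}
For $\lambda\ne0$ we test the equation with $u$ and obtain
\begin{equation}\label{testu}
|\lambda|\,\|u\|^2\le N\|u\|+N^2 .
\end{equation}
Thus $|\lambda|\|u\|\le CN$, and Lemma \ref{lem:split} applies to $y=(\lambda+\partial_1)u$ with $\|y\|\le CN$.

Let a hat denote the Fourier transform in $x_2$, and set $\hat u=(i\xi)^{-1}\widehat{\partial_2u}$. For almost every $\xi$ we have $\hat u(\cdot,\xi)\in H^1(\R)$ and
\[
(\lambda+\partial_1)\hat u=(-i\xi\hat h_0,\ \partial_1\hat h_0)+\hat f,\qquad f=\nabla^\perp h_1 .
\]
Put $m(\xi)=\sup_{x_1}|\hat u(x_1,\xi)|$. Test the equation with $\theta\hat u$, where $\theta(x_1)$ decreases linearly from $1$ to $0$ on a unit interval $I$ and is constant on either side of $I$. Since $\Re\lambda\ge0$, the real part gives
\[
\frac12\int_I|\hat u|^2\,dx_1\le\int_\R|\hat h_0|\big(|\xi\hat u|+|\partial_1\hat u|\big)dx_1+\int_I|\hat h_0||\hat u|\,dx_1+m\int_\R|\hat f|\,dx_1 .
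\]
With $\sup_I|\hat u|^2\le2\int_I(|\hat u|^2+|\partial_1\hat u|^2)$ we infer
\[
m^2\le C\int_\R\big(|\hat h_0|^2+|\widehat{\nabla u}|^2\big)dx_1+C\Big(\int_\R|\hat f|\,dx_1\Big)^2 .
\]
Now $\|f\|_{x_1}\le CN(1+|x_1|)^{-3/2}$, so Minkowski's inequality yields $\|m\|_{L^2}\le CN$. The inverse transform of $\hat u$ differs from $u$ by a function of $x_1$, which vanishes because $u\in L^6$. This proves the first estimate in \eqref{transport}. Dominated convergence gives $\|u\|_{x_1}\to0$, and \eqref{L6} gives the bound in $L^6$.

For the weighted bound, split $u(x_1,\cdot)$ at the frequency $|\xi|=r:=\delta x_1^{-1/2}$. By \eqref{Wbounds},
\[
\int_\R w^2|u|^2\,dx_2\le Cx_1^{-1/2}\Big(\int_{-r}^rm\,d\xi\Big)^2+C\delta^{-2}\|\partial_2u\|_{x_1}^2 .
\]
Since $x_1^{-1/2}|dx_1|=2\delta r^{-2}|dr|$, Hardy's inequality gives $\|wu\|^2\le C\delta N^2+C\delta^{-2}\|\nabla u\|^2$. It remains to rename $\delta$.
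\end{proof}

\subsection{The Oseen operator with a large wake}

Truncation far downstream does not make the wake term small. However, at frequency $\lambda$ it acts only where $x_1$ is comparable to $|\lambda|^{-2}$, and the flow carries disturbances through this region once. A monotone weight captures this. Let $\mathfrak m(\lambda)=\min(|\lambda|,|\lambda|^{1/2})$.

\begin{proposition}\label{prop:wake}
Let $(a,\nu)$ range in a compact subset of $\R\times(0,\infty)$. There are $R\ge2$ and $C>0$ such that for $\Re\lambda\ge0$, $u\in X_\lambda$ and $F\in L^2$ the equation
\[
(\lambda-L_O)u+a\dv B(W_Re_1,u)\doteq\dv F
\]
implies
\[
\mathfrak m(\lambda)\|u\|+\|\nabla u\|+\|wu\|+\|u\|_{L^6}\le C\|F\| .
\]
The first term is omitted for $\lambda=0$.
\end{proposition}

\begin{proof}
Put $G=\nu\nabla u-aB(W_Re_1,u)+F$ and $N=\|G\|+\|\nabla u\|$. Then $(\lambda+\partial_1)u\doteq\dv G$.

If $|\lambda|\ge1$, then \eqref{testu} gives $|\lambda|^{1/2}\|u\|\le2N$. The real part of the same identity gives $\nu\|\nabla u\|\le\|F\|+C\|W_Ru\|$. Hence $N\le C\|F\|+CR^{-1/2}N$, and the claim follows for large $R$.

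Let $|\lambda|\le1$. Lemma \ref{lem:transport} shows, uniformly in $R$,
\begin{equation}\label{Nbound}
N\le C(\|\nabla u\|+\|F\|),
\end{equation}
and it suffices to prove $\|\nabla u\|\le C\|F\|$. Let $h,p$ belong to $y=(\lambda+\partial_1)u$ as in Lemma \ref{lem:split}.

\medskip\noindent{\bf Step 1: A weighted energy inequality.}
For parameters $M,A\ge1$ define
\[
I=\{x_1\ge R:\ |\lambda|^2x_1\le A^2\},\qquad \kappa=M|\lambda|x_1^{-1/2}\mathbf 1_I,\qquad \rho(x_1)=\exp\Big(-\int_{-\infty}^{x_1}\kappa\Big).
\]
Then $\kappa\le MA/x_1$ on $I$ and $\rho_\infty:=\inf\rho\ge e^{-2MA}$. Moreover, $\rho=\rho_\infty$ on $[R,\infty)\setminus I$. Below, $C$ does not depend on $M,A,R$.

We test $y=\dv G-\nabla p$ with $\rho u$. To justify this, insert a cutoff $\theta(x_1/n)$ and note that $u$ and $p$ are square integrable on vertical strips. As $n\to\infty$, the additional transport term vanishes because $\|u\|_{x_1}\to0$, and the additional terms with $G$ and $p$ are $O(n^{-1/2})$. We obtain
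\[
\frac12\int\kappa\rho|u|^2+\Re(G,\rho\nabla u)\le C\int\kappa(|G|+|p|)|u|\le CMAR^{-1/2}N^2 .
\]
The last step uses $\|u\|_{x_1}\le CN$ and $\|p_1\|_{x_1}\le CNx_1^{-1/2}$. The wake contributes to $\Re(G,\rho\nabla u)$ the terms
\[
-a\int\rho W_R\,\partial_1|u_1|^2-a\,\Re\big(W_Ru_2,\ \rho(\partial_2u_1+\partial_1u_2)\big).
\]
After an integration by parts, the first is bounded by $CMAR^{-1/2}N^2$. Young's inequality for the second term and for the term with $F$ gives
\begin{equation}\label{wenergy}
\nu\int\rho|\nabla u|^2+\int\kappa\rho|u|^2\le C\|F\|^2+C\int\rho W_R^2|u_2|^2+CMAR^{-1/2}N^2 .
\end{equation}

\noindent{\bf Step 2: The transverse velocity.}
The first component of $y=\nabla^\perp h$ and $\dv u=0$ give $\partial_2(u_2-h)=\lambda u_1$. Hence
\[
\sup_{x_2}|u_2-h|^2\le|\lambda|\,\|u_2-h\|_{x_1}\|u_1\|_{x_1}\le C|\lambda|\big(\|u\|_{x_1}^2+\|h\|_{x_1}^2\big).
\]
For $x_1\in I$ we have $|\lambda|x_1^{-1/2}\le A/x_1$, so \eqref{Wbounds} yields
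\[
\int_\R W_R^2|u_2|^2\,dx_2\le C|\lambda|x_1^{-1/2}\|u\|_{x_1}^2+CAx_1^{-1}\|h\|_{x_1}^2 .
\]
By Lemma \ref{lem:split}, $\int_R^\infty x_1^{-1}\|h\|_{x_1}^2dx_1\le CN^2/R$. On $[R,\infty)\setminus I$ we use $W_R^2\le CA^{-2}|\lambda|^2$, $\rho=\rho_\infty$ and $|\lambda|\|u\|\le CN$. Altogether,
\[
\int\rho W_R^2|u_2|^2\le\frac CM\int\kappa\rho|u|^2+\frac{CA}RN^2+\frac{C\rho_\infty}{A^2}N^2 .
\]

\noindent{\bf Step 3: Choice of the parameters.}
Fix $M$ so that the first term is absorbed in \eqref{wenergy}. Dividing by $\rho_\infty$ we find
\[
\|\nabla u\|^2\le Ce^{2MA}\|F\|^2+C\big(A^{-2}+MAe^{2MA}R^{-1/2}\big)N^2 .
\]
By \eqref{Nbound} the last term is absorbed if we choose first $A$ and then $R$ large.
\end{proof}

\subsection{Resolvent estimates for periodic flows}

\begin{corollary}\label{cor:apriori}
Let $\K$ be a compact set of periodic flows. There is $C>0$ such that the following holds for every sufficiently large $R_1$, with $|u|_\loc=\|u\|_{L^2(\T\times B_{R_1})}$.
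\begin{enumerate}
\item[(i)] For every flow in $\K$, $\lambda\in\Sigma$ and $u\in\X_\lambda$ with $(\lambda+\M)u\doteq\dv F$,
\[
\|u\|_\X+\mathfrak m(\lambda)\|u\|_\T+\|\tilde u\|_{H^{1/2}(\T;L^2)}\le C\big(\|F\|_\T+|u|_\loc\big).
\]
\item[(ii)] Let $(\lambda^j+\M^j)u^j\doteq\dv F^j$ be a sequence of such equations. Suppose that the flows converge, $F^j\rightharpoonup F$ in $L^2$, and $|u^j|_\loc$ is bounded. If $|\lambda^j|\to\infty$, then $|u^j|_\loc\to0$. If $\lambda^j\to\lambda$, then a subsequence of $u^j$ converges, weakly in $\X_0$ and strongly with respect to $|\cdot|_\loc$, to a solution $u\in\X_\lambda$ of the limit equation.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $a$ from Lemma \ref{lem:far} and $R$ from Proposition \ref{prop:wake}. Move $\dv B(V-aW_Re_1,u)$ to the right side and apply the proposition to each $u^{(n)}$, with $\lambda+in\omega$ in place of $\lambda$. Note that $|\lambda+in\omega|\ge\max(|\lambda|,|n|\omega/2)$. We sum the squares, using Minkowski's inequality for the $L^6$ norm. This bounds the left side of (i) by $C(\|F\|_\T+\|Q_Ru\|_\T)$, where $Q_R=Q+|a|(W-W_R)$.

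The function $Q_R$ has the properties of $Q$ in Lemma \ref{lem:far}(i). With $D=\{|x|>R_1\}\cup\{Q_R>\Lambda\}$ we have
\[
\|Q_Ru\|_\T\le\|Q_R\|_{L^3(D)}[u]_\T+\Lambda|u|_\loc .
\]
For large $R_1$ and $\Lambda$ the first term is absorbed, uniformly on $\K$. This proves (i).

Part (ii) follows from (i), since bounded sets in $L^2(\T;H^1(B_r))\cap H^{1/2}(\T;L^2(B_r))$ are precompact in $L^2$. If $\lambda\ne0$, the term $\mathfrak m(\lambda^j)\|u^j\|_\T$ shows that the limit has finite energy.
\end{proof}

Now fix a nonsteady periodic flow. We have $\dot U(t)\ne0$ for all $t$, because $\dot U$ is a nontrivial periodic solution of the linearized equation. By compactness we can choose $R_1\ge3$ so large that
\begin{equation}\label{sigma}
\phi(t)=\frac{\mathbf 1_{B_{R_1}}\dot U(t)}{\|\dot U(t)\|_{L^2(B_{R_1})}^2},\qquad \sigma[u](t)=(u(t),\phi(t))
\end{equation}
are well defined. Then $\sigma[\dot U]=1$. The next proposition shows that adding the term $\sigma[u]\dot U$ removes the embedded exponent. No adjoint eigenfunction is needed for this.

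\begin{proposition}\label{prop:resolvent}
Let the flow be spectrally stable. There is $C>0$ such that for all $\lambda\in\Sigma$ and $u\in\X_\lambda$
\[
(\lambda+\M)u+\sigma[u]\dot U\doteq\dv F\quad\Longrightarrow\quad[u]_\T\le C\|F\|_\T .
\]
\end{proposition}

\begin{proof}
By \eqref{Z}, Corollary \ref{cor:apriori} applies with $F-\sigma[u]Z$ in place of $F$. So it suffices to prove $|u|_\loc\le C\|F\|_\T$. If this fails, part (ii) of the corollary yields $\lambda\in\Sigma$ and $0\ne u\in\X_\lambda$ with
\[
(\lambda+\M)u+\sigma\dot U\doteq0,\qquad\sigma=\sigma[u].
\]
Put $c=0$ if $\lambda\ne0$, and let $c$ be the mean of $\sigma$ if $\lambda=0$. Then $\dot\theta+\lambda\theta=\sigma-c$ has a periodic solution $\theta$, and $(\lambda+\M)(u+\theta\dot U)\doteq-c\,\dot U$. Definition \ref{def:stable} gives $u+\theta\dot U=\alpha\dot U$ with $\lambda\alpha=-c$. Hence $c=0$. If $\lambda\ne0$ then $\alpha=0$, and if $\lambda=0$ we absorb $\alpha$ into $\theta$.

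In both cases $u=-\theta\dot U$. Therefore $\sigma=-\theta$ and $\dot\theta+(\lambda+1)\theta=0$. Since $\theta$ is periodic and $\Re\lambda\ge0$, we get $\theta=0$, a contradiction.
\end{proof}

\subsection{Floquet exponents on the Hopf branch}

Let Assumptions \ref{A1}--\ref{A3} hold. We apply Corollary \ref{cor:apriori} to a compact piece of the branch containing $\eps=0$. The Floquet operators are
\begin{gather*}
\M(\eps)=\M_0+\eps\M_1+\eps^2\M_2+\dots,\qquad \M_0=\omega_0\partial_s-L_\star,\\
\M_1=\dv B(Y_1,\cdot),\qquad \M_2=\omega_2\partial_s-\nu_2\Delta+\dv B(Y_2,\cdot).
\end{gather*}
Expanding in a Fourier series, Assumptions \ref{A1} and \ref{A2} give for $\lambda\in\Sigma(\omega_0)$
\begin{equation}\label{kernel}
0\ne u\in\X_\lambda,\ \ (\lambda+\M_0)u\doteq0\quad\Longrightarrow\quad\lambda=0,\ \ u\in\operatorname{span}(Y_1,\partial_sY_1).
\end{equation}
Let $\psi_0\in H^1_\sigma$ satisfy $L_\star^*\psi_0=-i\omega_0\psi_0$ and $(\varphi_0,\psi_0)=1$. For real $u$ define
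\[
\ell_1(u)+i\ell_2(u)=2(u^{(1)},\psi_0),
\]
and extend $\ell_1,\ell_2$ complex linearly. These functionals are dual to $Y_1,\partial_sY_1$. They apply whenever the modes $n=\pm1$ lie in the dual of $H^1_\sigma$, and $\ell_j(\M_0u)=0$ for $u\in\X_0$.

The product of two means does not contribute to the modes $\pm1$. Hence, by \eqref{embed},
\[
|\ell_j(\dv B(Y,u))|\le C\|\bar Y\|_{L^\infty}\|\tilde u\|_\T+C\big\|\sup\nolimits_s|\tilde Y|\big\|_{L^3}[u]_\T\le C\|Y\|_\B\|u\|_\X .
\]
It follows that
\begin{equation}\label{ellM}
\ell_j(\M(\eps)u)=\eps\,\ell_j(\M_1u)+\eps^2\ell_j(\M_2u)+O(|\eps|^3\|u\|_\X),
\end{equation}
where $\ell_j\M_1$ and $\ell_j\M_2$ are bounded functionals on $\X_0$. Since products of modes $\pm1$ contain only the modes $0,\pm2$, we also have
\begin{equation}\label{parity}
\ell_j(\M_1Y_1)=\ell_j(\M_1\partial_sY_1)=0 .
\end{equation}

Put $P^\eps=\eps^{-1}\partial_sV^\eps$. Then $\M(\eps)P^\eps\doteq0$ and $P^\eps=\partial_sY_1+O(\eps)$ in $L^2$. By \eqref{Z} and $i\omega_0\varphi_0\doteq L_\star\varphi_0$, both $P^\eps$ and $Y_1$ are, up to gradients, divergences of tensors which are bounded in $L^2$ uniformly in $\eps$.

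\begin{lemma}\label{lem:border}
For small $\eps\ne0$, $\lambda\in\Sigma(\omega(\eps))$, $r\in\X_\lambda$ and $c,d\in\C$, the equations
\[
(\lambda+\M(\eps))r\doteq dY_1+cP^\eps+\dv F,\qquad\ell_1(r)=\ell_2(r)=0
\]
imply $\|r\|_\X+|c|+|d|\le C\|F\|_\T$, with $C$ independent of $\eps$ and $\lambda$.
\end{lemma}

\begin{proof}
Applying $\ell_1,\ell_2$ and \eqref{ellM} gives $|c|+|d|\le C\|F\|_\T+C|\eps|\|r\|_\X$. With Corollary \ref{cor:apriori}(i) we obtain $\|r\|_\X\le C(\|F\|_\T+|r|_\loc)$ for small $\eps$. If the lemma were false, there would be a sequence with $\eps\to0$, $F\to0$ and $|r|_\loc=1$. Along it $c,d\to0$. Corollary \ref{cor:apriori}(ii) then yields a nontrivial solution of $(\lambda+\M_0)r\doteq0$ with $\ell_1(r)=\ell_2(r)=0$. This contradicts \eqref{kernel}.
\end{proof}

The reduced equation need not be analytic at $\lambda=0$. Weak convergence nevertheless identifies its leading term in the right half-plane. The algebra in the second half of the next proof is that of the classical theory \cite{JS,CR}.

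\begin{lemma}\label{lem:reduced}
Let $\eps\ne0$ be small, $\lambda\in\Sigma(\omega(\eps))$, and let $u\in\X_\lambda$ and $c,d\in\C$ solve
\begin{equation}\label{bordered}
(\lambda+\M(\eps))u\doteq dY_1+cP^\eps,\qquad\ell_1(u)=1,\quad\ell_2(u)=0 .
\end{equation}
Then $|d-\lambda|\le C\eps^2$, and $(d-\lambda)/\eps^2\to2\beta$ as $(\eps,\lambda)\to(0,0)$.
\end{lemma}

\begin{proof}
The function $r=\eps^{-1}(u-Y_1)$ satisfies $\ell_1(r)=\ell_2(r)=0$ and
\begin{equation}\label{req}
(\lambda+\M(\eps))r\doteq\frac{d-\lambda}\eps Y_1+\frac c\eps P^\eps-\M_1Y_1+\dv F^\eps,\qquad\|F^\eps\|_\T\le C|\eps| .
\end{equation}
By Lemma \ref{lem:border}, $\|r\|_\X\le C$. We apply $\ell_j$ to \eqref{bordered} and use \eqref{ellM} and \eqref{parity}:
\[
(d-\lambda)\delta_{j1}+c\,\ell_j(P^\eps)=\eps^2\ell_j(\M_2Y_1+\M_1r)+O(|\eps|^3).
\]
The case $j=2$ gives $c=O(\eps^2)$. The case $j=1$ then gives
\begin{equation}\label{dlambda}
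d-\lambda=\eps^2\ell_1(\M_2Y_1+\M_1r)+O(|\eps|^3),
\end{equation}
which proves the first claim. Consider a sequence $(\eps,\lambda)\to0$. By \eqref{req} and Corollary \ref{cor:apriori}(ii), a subsequence of $r$ converges weakly in $\X_0$ to a solution of $\M_0r_0\doteq-\M_1Y_1$.

Let $V_\star'=\partial_\nu V_\star(\nu_0)$, so that $\M_0V_\star'\doteq\Delta V_\star$. Put $Y=Y_2-\nu_2V_\star'\in\X_0$. The terms of order $\eps^2$ and $\eps^3$ in the equation for $V^\eps$ read
\[
\M_0Y\doteq-\tfrac12\M_1Y_1,\qquad \M_0Y_3+\M_2Y_1\doteq0 .
\]
By the first equation, \eqref{kernel} and \eqref{parity}, we have $\ell_1(\M_1r_0)=2\ell_1(\M_1Y)$. By the second, $\ell_1(\M_2Y_1)=0$.

Finally, let $L'=\Delta-\dv B(V_\star',\cdot)$ be the $\nu$-derivative of the linearization along the steady branch. Then $\mu'(\nu_0)=(L'\varphi_0,\psi_0)$, so $\ell_1(L'Y_1)=\Re\mu'(\nu_0)$. Applying $\ell_1$ to the identity
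\[
\M_2Y_1=\omega_2\partial_sY_1-\nu_2L'Y_1+\M_1Y
\]
gives $\ell_1(\M_1Y)=\beta$. The second claim now follows from \eqref{dlambda}.
\end{proof}

\begin{theorem}\label{thm:floquet}
Let Assumptions \ref{A1}--\ref{A4} hold and let $\eps\ne0$ be small. If $\beta>0$, the flow $V^\eps$ is spectrally stable. If $\beta<0$, then $\lambda+\M(\eps)$ has a nontrivial null vector in $\X_\lambda$ for some real $\lambda=2|\beta|\eps^2+o(\eps^2)$.
\end{theorem}

\begin{proof}
Let $\beta>0$. Suppose that $(\lambda+\M(\eps))u\doteq cP^\eps$ with $\lambda\in\Sigma$ and $u\in\X_\lambda\setminus\operatorname{span}(P^\eps)$. Subtracting a multiple of $P^\eps$ changes only $c$, so we may assume $\ell_2(u)=0$. Lemma \ref{lem:border} shows $\ell_1(u)\ne0$. After normalization, \eqref{bordered} holds with $d=0$. Lemma \ref{lem:reduced} gives first $|\lambda|\le C\eps^2$ and then $\lambda=-2\beta\eps^2+o(\eps^2)$. For small $\eps$ this contradicts $\Re\lambda\ge0$.

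Let $\beta<0$ and $\lambda>0$. The operator $\lambda+\omega\partial_s-L_O$ is an isomorphism
\[
L^2(\T;H^1_\sigma)\cap H^1(\T;(H^1_\sigma)')\to L^2(\T;(H^1_\sigma)').
\]
The perturbation $\dv B(V^\eps,\cdot)$ is compact, since $V^\eps$ is bounded and vanishes at infinity. Hence the system \eqref{bordered} for $(u,c,d)$ is Fredholm of index zero. It is injective by Lemma \ref{lem:border}. So it has a unique solution, which is real and continuous in $\lambda>0$.

By Lemma \ref{lem:reduced}, $d$ changes sign between $\lambda=|\beta|\eps^2$ and $\lambda=3|\beta|\eps^2$, and a zero of $d$ has the stated expansion. At such a zero, $u-\lambda^{-1}cP^\eps$ is a null vector. It is nontrivial because $u\ne0$ and $\ell_2(u)=0\ne\ell_2(P^\eps)$.
\end{proof}

\section{Estimates of the linear evolution}\label{sec4}

From now on we fix a spectrally stable periodic flow. On an interval $J=(t_0,t_1)$ with $t_1\le\infty$ we consider
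\begin{equation}\label{linear}
v_t\doteq L(t)v-\sigma[v]\dot U+\dv F+f,\qquad v(t_0)=v_0\in H .
\end{equation}
It has a unique solution in the energy class. We put $E_J(v)=\sup_{t\in J}\|v(t)\|+[v]_J$. Since $v$ vanishes on the obstacle, Poincar\'e's inequality gives
\begin{equation}\label{sigmabound}
|\sigma[v]|\le C\min(\|v\|,\|\nabla v\|).
\end{equation}
Together with \eqref{Z} and Lemma \ref{lem:far} this shows
\begin{equation}\label{Gamma}
Lv-\sigma[v]\dot U\doteq L_Ov-\dv\Gamma v,\qquad \Gamma v:=B(V,v)+\sigma[v]Z,\qquad\|\Gamma v\|_J\le C[v]_J .
\end{equation}

\begin{theorem}\label{thm:linear}
There is $C>0$, independent of $J$, such that the solution of \eqref{linear} satisfies
\[
E_J(v)\le C\big(\|v_0\|+\|F\|_J+\|f\|_{L^1(J;L^2)}\big).
\]
If $t_1=\infty$ and the right side is finite, then $\|v(t)\|\to0$ as $t\to\infty$.
\end{theorem}

\begin{proof}
\noindent{\bf Step 1: The Oseen semigroup.}
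The function $v=e^{tL_O}v_0$ satisfies $\frac d{dt}\|v\|^2=-2\nu\|\nabla v\|^2$. We claim that $\|v(t)\|\to0$. The adjoint $L_O^*$ is injective, so it suffices to consider $v_0=L_Oz_0$. With $z=e^{tL_O}z_0$ we have
\[
\|v\|^2=(L_Oz,v)\le\|\nabla z\|(\nu\|\nabla v\|+\|v\|).
\]
So the decreasing function $\|v\|^2$ is integrable, which proves the claim. The same holds for $e^{tL_O^*}$.

\medskip\noindent{\bf Step 2: Subexponential growth.}
Let $F=f=0$. The map $v_0\mapsto\Gamma v\in L^2((0,T)\times\Omega)$ is compact, by the Aubin--Lions lemma and the decay of $V$. Hence the period map is a compact perturbation of the contraction $e^{TL_O}$, and its spectrum outside the closed unit disc consists of isolated eigenvalues. An eigenvalue $e^{\lambda T}$ with $\lambda\in\Sigma$ would give a periodic function $e^{-\lambda t}v$ which violates Proposition \ref{prop:resolvent}. So the spectral radius is at most one.

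\medskip\noindent{\bf Step 3: Zero initial data.}
Let $v_0=f=0$. We may assume that $J$ is bounded. Extend $F$ by zero, and continue $v$ as a solution on $\R$ which vanishes for $t<t_0$. For $\lambda=\alpha+i\theta\in\Sigma$ with $\alpha>0$, the series
\[
u_\lambda(t)=\sum_{n\in\mathbb Z}e^{-\lambda(t+nT)}v(t+nT)
\]
converges in $L^2(0,T;H^1_\sigma)$ by Step 2. Its sum solves the equation of Proposition \ref{prop:resolvent} with the corresponding transform of $F$. For almost every $x$, Parseval's identity gives
\[
\frac1\omega\int_{-\omega/2}^{\omega/2}\int_0^T|u_\lambda(x,t)|^2\,dt\,d\theta=\int_\R e^{-2\alpha t}|v(x,t)|^2\,dt .
\]
With Minkowski's inequality for the $L^6$ norm we obtain $[e^{-\alpha t}v]_\R\le C\|e^{-\alpha t}F\|_\R$. Letting $\alpha\to0$ yields
\begin{equation}\label{zerodata}
[v]_\R\le C\|F\|_\R .
\end{equation}
The same argument, based on Proposition \ref{prop:wake} with $a=0$, proves \eqref{zerodata} for the equation $v_t\doteq L_Ov+\dv F$.

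\medskip\noindent{\bf Step 4: General data.}
For $t\le0$ put $z(t)=e^{-tL_O^*}v_0$. Then $z_t\doteq L_Oz-2\nu\Delta z$ and $\|\nabla z\|_{(-\infty,0)}\le C\|v_0\|$. Solve the Oseen equation with zero data at time $-n$ and with $F=-2\nu\mathbf 1_{(-n,0)}\nabla z$. For $t\ge0$ the solution equals $e^{tL_O}(v_0-e^{nL_O}z(-n))$, and $z(-n)\to0$ by Step 1. Thus \eqref{zerodata} gives
\[
[e^{tL_O}v_0]_{(0,\infty)}\le C\|v_0\| .
\]
For $f=0$ we now apply \eqref{zerodata} and \eqref{Gamma} to $v-e^{(t-t_0)L_O}v_0$ and obtain the bound for $[v]_J$. The term $f$ is included by Duhamel's formula.

Finally, $v$ solves the Oseen equation with force $\dv(F-\Gamma v)+f$. For $t_0\le t'\le t$ the energy inequality gives
\[
\|v(t)\|\le\|e^{(t-t')L_O}v(t')\|+C\|F-\Gamma v\|_{(t',t)}+C\|f\|_{L^1(t',t;L^2)} .
\]
The choice $t'=t_0$ bounds $\sup\|v\|$. Letting first $t\to\infty$ and then $t'\to\infty$ proves the last assertion.
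\end{proof}

\section{Decomposition of the dynamics}\label{sec5}

Let $u$ solve \eqref{NS} with $u(0)=U(0)+v_0$. We define the phase by the ordinary differential equation
\begin{equation}\label{phase}
\dot\tau=1+\sigma,\qquad\sigma=\big(u(t)-U(\tau),\phi(\tau)\big),\qquad\tau(0)=0 .
\end{equation}
Its right side is continuous in $t$, and smooth and periodic in $\tau$. So $\tau$ exists globally. The difference $v=u-U(\tau)$ belongs to the energy class and solves
\begin{equation}\label{veq}
v_t\doteq L(\tau)v-\sigma\dot U(\tau)-\dv(v\otimes v).
\end{equation}
As long as $|\sigma|\le\frac12$ we use $\tau$ as the time variable. We denote it by $t$ again, until we return to the original time in the proof of Theorem \ref{thm:general}.

\begin{lemma}\label{lem:nonlinear}
In the new time, $\sigma=\sigma[v]$ and $v$ solves \eqref{linear} with $f=0$ and a tensor $F$ satisfying
\begin{equation}\label{Fbound}
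|F|\le C\big(|v|^2+|\sigma|(|v|+|\nabla v|)+\sigma^2|Z|\big),\qquad\|F\|\le C\|v\|\,\|\nabla v\| .
\end{equation}
\end{lemma}

\begin{proof}
The change of time divides the right side of \eqref{veq} by $1+\sigma$. This gives \eqref{linear} with
\[
F=-\frac1{1+\sigma}\Big(v\otimes v+\sigma\big(\nu\nabla v-v\otimes e_1-\Gamma v\big)\Big).
\]
The pointwise bound holds because $V$ is bounded. The second bound follows from \eqref{sigmabound} and Ladyzhenskaya's inequality $\|v\|_{L^4}^2\le C\|v\|\|\nabla v\|$.
\end{proof}

\section{Nonlinear stability}\label{sec6}

\begin{proposition}\label{prop:orbital}
If $\|v_0\|$ is sufficiently small, then $|\sigma|\le\frac12$ for all times, $\|v(t)\|\to0$, and
\begin{equation}\label{Etail}
E_{(t,\infty)}(v)\le C\|v(t)\|,\qquad t\ge0 .
\end{equation}
If in addition $v_0\in H^1_\sigma$, then
\begin{equation}\label{H1tail}
\sup_{t'\ge t}\|v(t')\|_{H^1}+\|v_t\|_{(t,\infty)}\le C\|v(t)\|_{H^1}.
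\end{equation}
\end{proposition}

\begin{proof}
Theorem \ref{thm:linear} and \eqref{Fbound} give $E_J(v)\le C\|v(t_0)\|+CE_J(v)^2$ on every interval $J=(t_0,t_1)$ on which $|\sigma|\le\frac12$. The quantity $E_{(0,t)}(v)$ is continuous in $t$ and controls $|\sigma|$. A continuity argument gives $E_{(0,\infty)}(v)\le C\|v_0\|$ and $|\sigma|\le\frac12$. Then \eqref{Etail} follows by absorption, and $\|v(t)\|\to0$ by Theorem \ref{thm:linear}.

Let $A_S$ be the Stokes operator, for which $\|D^2v\|\le C(\|A_Sv\|+\|\nabla v\|)$. Then
\[
\|v\cdot\nabla v\|^2\le\delta\big(\|A_Sv\|^2+\|\nabla v\|^2\big)+C_\delta\|v\|^2\|\nabla v\|^4 .
\]
Testing \eqref{veq} with $A_Sv$ gives, for some $c>0$,
\[
\frac d{dt}\|\nabla v\|^2+c\|A_Sv\|^2\le C\big(\|\nabla v\|^2+\|v\cdot\nabla V\|^2\big)+C\|v\|^2\|\nabla v\|^4 .
\]
Since $\sup_s|\nabla V|\in L^3$, we have $\|v\cdot\nabla V\|_J\le C[v]_J$. Moreover, $\int_0^\infty\|v\|^2\|\nabla v\|^2\,dt\le C$. Gronwall's lemma and \eqref{Etail} bound $\sup_{t'\ge t}\|\nabla v(t')\|$ and $\|A_Sv\|_{(t,\infty)}$ by $C\|v(t)\|_{H^1}$. The equation then bounds $v_t$.
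\end{proof}

So far we know $\sigma\in L^2$, whereas an asymptotic phase requires convergence of $\int\sigma$. We obtain it in two steps: a small global rate, and a gain of half a power near the obstacle.

Assume $v_0\in H^1_\sigma$ and $\xi_0<\infty$, where without loss of generality $\frac12<k<1$. Put
\[
G=\nu\nabla v-\Gamma v+F,\qquad g(t)=\|G(t)\|+\|\nabla v(t)\|+\|v_t(t)\| .
\]
Then $(\partial_t+\partial_1)v\doteq\dv G$, and Proposition \ref{prop:orbital} gives
\begin{equation}\label{gtail}
\int_t^\infty g^2\le C\|v(t)\|_{H^1}^2 .
\end{equation}
For almost every $t$, Lemma \ref{lem:split} applies to $y=(\partial_t+\partial_1)v$ and provides $h(t),p(t)$ with $N\le g(t)$. Let $\Psi_0$ be a stream function of $v_0$. Integration along characteristics in $\R^2$ gives
\begin{equation}\label{Psi}
v=\nabla^\perp\Psi,\qquad\Psi(x+te_1,t)=\Psi_0(x)+\int_0^th(x+t'e_1,t')\,dt' .
\end{equation}

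\begin{lemma}\label{lem:global}
For every sufficiently small $\gamma>0$ there is $C$ such that
\[
\|v(t)\|_{H^1}\le C\xi_0(1+t)^{-\gamma},\qquad\int_0^tg\le C\xi_0(1+t)^{\frac12-\gamma}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal J_r$ be a standard mollifier at scale $r\ge1$. We use
\[
\|\mathcal J_r\|_{L^1\to L^2}+\|\nabla\mathcal J_r\|_{L^2\to L^2}\le Cr^{-1},\qquad\|\nabla\mathcal J_r\|_{L^1\to L^2}\le Cr^{-2}.
\]
Splitting $v_0$ at $|x|=r$ gives $\|\mathcal J_rv_0\|\le C\xi_0r^{-k}$. Split $h_1$ by a smooth cutoff at the same radius. The inner part has $L^1$ norm at most $Crg$, and the gradient of the outer part has $L^2$ norm at most $Cg/r$. Hence $\|\mathcal J_r\nabla^\perp h\|\le Cg/r$. Finally, $\|v-\mathcal J_rv\|\le Cr\|\nabla v\|$. With $r=(1+t)^{1/2}$, formula \eqref{Psi} yields
\begin{equation}\label{splitting}
\|v(t)\|_{H^1}\le C\Big(\xi_0(1+t)^{-\frac k2}+(1+t)^{-\frac12}\int_0^tg+(1+t)^{\frac12}g(t)\Big).
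\end{equation}

For $0<\gamma\le\frac18$ and $S>0$ consider the finite quantities
\[
I_1=\int_0^\infty(1+\min(t,S))^{2\gamma}g^2\,dt,\qquad I_2=\int_0^S(1+t)^{2\gamma-1}\|v\|_{H^1}^2\,dt .
\]
Fubini's theorem and \eqref{gtail} give $I_1\le C\xi_0^2+C\gamma I_2$. Estimate \eqref{splitting} and Hardy's inequality
\[
\int_0^S(1+t)^{2\gamma-2}\Big(\int_0^tg\Big)^2dt\le\frac4{(1-2\gamma)^2}\int_0^S(1+t)^{2\gamma}g^2\,dt
\]
give $I_2\le C\xi_0^2+CI_1$. These constants do not depend on $\gamma$ or $S$. For small $\gamma$ we conclude $I_1+I_2\le C\xi_0^2$, uniformly in $S$. The first assertion follows from the bound on $I_2$ and \eqref{H1tail}. The second follows from the bound on $I_1$ by the Cauchy--Schwarz inequality.
\end{proof}

We fix such a $\gamma$ with $\gamma\le k-\frac12$. The bulk of the perturbation travels downstream with unit speed, and we remove it by a cutoff which travels along.

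\begin{lemma}\label{lem:local}
If $\|v_0\|$ is sufficiently small, then for all $S\ge32R_1$
\[
\|\sigma\|_{L^2(S,2S)}+\|v(S)\|_{L^2(B_{S/4})}\le C\delta_S,\qquad\delta_S:=\xi_0S^{-\frac12-\gamma}\log S .
\]
\end{lemma}

\begin{proof}
\noindent{\bf Step 1: The cutoff.}
Let $J=(0,2S)$ and $D=B_{2R_1}$. Choose smooth functions $\zeta,\chi_0$ with values in $[0,1]$ such that $\zeta=1$ on $B_{R_1}$, $\operatorname{supp}\zeta\subset D$, $\chi_0=0$ on $B_{1/4}$ and $\chi_0=1$ outside $B_{1/2}$. Set
\[
\chi(x,t)=\chi_0\Big(\frac{(1-\zeta(x))x-te_1}S\Big),\qquad\chi_*(t)=\chi_0\Big(-\frac{te_1}S\Big).
\]
Then $\chi=\chi_*$ on $B_{R_1}$, and $\chi_*=1$ for $t\ge S$. The derivatives of $\chi$ are supported in the annulus $A_t=\{S/8<|x-te_1|<S\}\subset B_{3S}$, and
\begin{equation}\label{chi}
|\nabla\chi|\le\frac CS,\quad|\nabla^2\chi|\le\frac C{S^2}+\frac CS\mathbf 1_D,\quad|(\partial_t+\partial_1)\chi|\le\frac CS\mathbf 1_D,\quad|\chi-\chi_*|\le C\frac{\eta^k}{S^k}.
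\end{equation}
Normalize $\Psi_0$ to have mean zero on $A_0$, and put
\[
z=\nabla^\perp(\chi\Psi)=\chi v+b,\qquad b=\Psi\nabla^\perp\chi .
\]
Then $z(t)\in H^1_\sigma$ and $\sigma[z]=\chi_*\sigma$.

\medskip\noindent{\bf Step 2: The corrector $b$.}
Lemma \ref{lem:split} gives
\begin{equation}\label{hp}
\|h(t)\|_{L^2(A_t)}+\|p(t)\|_{L^2(A_t\setminus B_2)}\le C\sqrt{\log S}\,g(t),
\end{equation}
and Poincar\'e's inequality gives $\|\Psi_0\|_{L^2(A_0)}\le C\xi_0S^{1-k}$. By \eqref{Psi} we have $S^{-1}\mathbf 1_{A_t}|\Psi(x,t)|\le b^*(x-te_1)$ for $t\in J$, where
\[
b^*(x)=\frac{\mathbf 1_{A_0}(x)}S\Big(|\Psi_0(x)|+\int_J|h(x+te_1,t)|\,dt\Big),\qquad\|b^*\|\le\frac{C\delta_S}{\sqrt{\log S}} .
\]
Here we used Lemma \ref{lem:global}. The same lemma gives $S^{-1}\|v\|_J\le C\delta_S/\log S$.

The means of $\Psi(t)$ over $B_r$ and $B_{2r}$ differ by at most $C\|v(t)\|$, and so do the means over $A_t$ and $B_{3S}$. Therefore
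\[
\|\Psi(t)\|_{L^2(D)}\le C\big(\|b^*\|+\|v(t)\|\log S\big),\qquad S^{-1}\|\mathbf 1_D\Psi\|_J\le C\delta_S .
\]
With \eqref{chi} we obtain
\begin{equation}\label{bbound}
\sup_J\|b\|+\|\nabla b\|_J+\|\nabla z-\chi\nabla v\|_J+\|\Psi(\partial_t+\partial_1)\chi\|_J\le C\delta_S .
\end{equation}

Since $|b|\le Cb^*(x-te_1)$, we have $\int_J\int_\R|b|^2\,dx_2\,dt\le C\|b^*\|^2$ for every $x_1$. As $w^2\le1/x_1$ and $b$ vanishes for $x_1>3S$, this gives $\|wb\|_J\le C\delta_S$. Inequality \eqref{L6} with values in $L^2(J)$ bounds the $L^6$ part of $[b]_J$. Hence $[b]_J\le C\delta_S$, and by Lemma \ref{lem:far}
\begin{equation}\label{Vb}
\|B(V,b)\|_J\le C\delta_S .
\end{equation}

\noindent{\bf Step 3: The equation for $z$.}
From $(\partial_t+\partial_1)\Psi=h$ and $\nabla^\perp h=\dv G-\nabla p$ we get
\[
(\partial_t+\partial_1)z\doteq\dv(\chi G)+\nabla^\perp\big(\Psi(\partial_t+\partial_1)\chi\big)+f,\qquad f=h\nabla^\perp\chi+p\nabla\chi-G\nabla\chi .
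\]
By \eqref{hp} and Lemma \ref{lem:global}, $\|f\|_{L^1(J;L^2)}\le C\delta_S$. Further,
\[
\chi G=\nu\nabla z-\Gamma z+\chi F+\Big(\nu(\chi\nabla v-\nabla z)+B(V,b)-\sigma(\chi-\chi_*)Z\Big).
\]
Lemma \ref{lem:far}(ii) and \eqref{chi} give $\|\sigma(\chi-\chi_*)Z\|_J\le C\xi_0S^{-k}\le C\delta_S$. In view of \eqref{bbound} and \eqref{Vb}, $z$ solves \eqref{linear} with the force $\dv(\chi F+F')+f$, where $\|F'\|_J\le C\delta_S$. Also $\|z(0)\|\le C\delta_S$, because $\chi(\cdot,0)$ vanishes on $B_{S/8}$.

By \eqref{Fbound},
\[
\|\chi F\|_J\le C\Big(\|v\|_{L^4_{t,x}}\|\chi v\|_{L^4_{t,x}}+\|\sigma\|_{L^2}\sup_J\|\chi v\|+\|\sigma\|_{L^\infty}\big(\|\chi\nabla v\|_J+\|\sigma\chi Z\|_J\big)\Big).
\]
In each product the first factor is at most $C\|v_0\|$. The second is at most $C(E_J(z)+\delta_S)$, by \eqref{bbound}, Ladyzhenskaya's inequality and $\chi_*\sigma=\sigma[z]$. Theorem \ref{thm:linear} now gives
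\[
E_J(z)\le C\delta_S+C\|v_0\|E_J(z),
\]
where the second constant does not depend on $k$. So $E_J(z)\le C\delta_S$ for small $\|v_0\|$. Since $\sigma=\sigma[z]$ on $(S,2S)$ and $v(S)=z(S)$ on $B_{S/4}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We return to the original time $t$ and recall that $\frac12\le\dot\tau\le\frac32$. Part (i) follows from Proposition \ref{prop:orbital} and \eqref{sigmabound}.

For (ii), Lemma \ref{lem:local} gives $\int_S^{2S}|\sigma|\,d\tau\le C\xi_0S^{-\gamma}\log S$. We sum over dyadic $S$ and use (i) on a bounded initial interval. This yields
\[
\int_t^\infty|\dot\tau-1|\,dt'\le C\xi_0(1+t)^{-\gamma/2}.
\]
Hence $\tau(t)-t$ converges to a limit $\tau_\infty$ at this rate. Since $\dot U$ is bounded in $H^1$, Lemma \ref{lem:global} gives the first estimate in (ii) with $\gamma/2$ in place of $\gamma$. The second follows from Lemma \ref{lem:local} with $S=\tau(t)\ge t/2$. No constant in the proof depends on the origin of time.
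\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hopf}]
Part (i) follows from Theorems \ref{thm:floquet} and \ref{thm:general}.

For (ii), let $U$ be the solution belonging to $V^\eps$ and consider the smooth map $\Pi:H\to H$, $v_0\mapsto u(T)-U(0)$. As in Step 2 of the proof of Theorem \ref{thm:linear}, the spectrum of $D\Pi(0)$ outside the closed unit disc consists of isolated eigenvalues. By Theorem \ref{thm:floquet} there is at least one. Choose $r>1$ below its modulus such that the circle of radius $r$ contains no spectrum. Let $H_+\ne\{0\}$ be the spectral subspace for the exterior of this circle.

The local strong unstable manifold of $\Pi$ (see \cite[Sec.~5]{HPS}) is tangent to $H_+$, and each of its points has a backward orbit tending to $0$. The orbit of $U$ is a smooth embedded circle. Its tangent $\dot U(0)$ is fixed by $D\Pi(0)$ and therefore does not lie in $H_+$. So the manifold contains a point $v_+$ for which $U(0)+v_+$ has positive distance from the orbit. The points of the backward orbit of $v_+$ are the required initial perturbations.
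\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:far}}\label{appA}

(i) The fundamental tensor $\mathsf E$ of the Oseen system is given by (cf.\ \cite[Sec.~VII.3]{GaldiBook})
\begin{gather*}
\mathsf E_{11}=\mathsf k+\partial_1\Theta,\qquad\mathsf E_{12}=\mathsf E_{21}=\partial_2\Theta,\qquad\mathsf E_{22}=-\partial_1\Theta,\\
\mathsf k=\frac1{2\pi\nu}e^{x_1/2\nu}K_0\Big(\frac{|x|}{2\nu}\Big),\qquad\Theta=-\frac1{2\pi}\log|x|-\nu\mathsf k .
\end{gather*}
The expansions of the Bessel function $K_0$ give $|\nabla\mathsf E|\le C|x|^{-1}$ for $|x|\le1$. For $|x|\ge1$ they give
\begin{gather*}
|\mathsf E-(4\pi\nu)^{-1/2}We_1\otimes e_1|\le C|x|^{-1},\\
|\nabla\mathsf E|\le C|x|^{-1}e^{-c(|x|-x_1)}+C|x|^{-2},\qquad|\partial_1\mathsf E|\le C|x|^{-3/2}e^{-c(|x|-x_1)}+C|x|^{-2}.
\end{gather*}
In particular, $\nabla\mathsf E\in L^{3/2,\infty}$ and $\partial_1\mathsf E\in L^{6/5}$, locally uniformly in $\nu$.

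Extend $V$ by $-e_1$ to the obstacle and put $\mathsf R=\overline{V\otimes V}$. By \eqref{embed}, $\mathsf R_{12}$ is bounded in $L^{18/13}$ and $\mathsf R_{11}-\mathsf R_{22}$ is bounded in $L^{9/5}$, uniformly on $\K$. Let $\bar P$ be the averaged pressure, normalized to mean zero on $\Omega\cap B_2$ and extended by zero. Then
\[
-L_O\bar V+\nabla\bar P+\dv\mathsf R=\mathsf f\quad\text{in }\R^2,
\]
where $\mathsf f$ is supported on $\partial\Omega$ and bounded in $H^{-1}$. Absorbing $\mathsf R_{22}I$ into the pressure, we obtain
\[
\bar V=\mathsf E*\mathsf f-(\partial_1\mathsf Ee_1)*(\mathsf R_{11}-\mathsf R_{22})-(\partial_2\mathsf Ee_1+\partial_1\mathsf Ee_2)*\mathsf R_{12}.
\]
Indeed, the difference of the two sides is a tempered solution of the homogeneous Oseen system, hence a polynomial. It vanishes because outside a disc it lies in a sum of $L^p$ spaces with finite exponents.

By Young's inequality and its weak version, the last two convolutions are bounded in $L^{18/7}$. For $|x|\ge3$ we have $\mathsf E*\mathsf f=\mathsf E(x)\langle\mathsf f,1\rangle+O(|x|^{-1})$. With $a=(4\pi\nu)^{-1/2}\langle\mathsf f_1,1\rangle$ and \eqref{embed}, it follows that $Q$ is bounded in $L^{18/7}$.

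On the other hand, $Q\le\sup_s|V|+|a|W$. By \eqref{embed} and the compactness of $\K$, $Q$ is bounded in $L^6$ and $\|Q\|_{L^6(|x|>r)}\to0$ uniformly. Interpolation between $L^{18/7}$ and $L^6$ proves the claims on $Q$. The bound for $\||V|u\|_J$ follows from $W\le Cw$ and H\"older's inequality.

\medskip
(ii) Let $0<k<1$ and $\rho=\min(\max(|x|,2)^k,n)$. Constants will not depend on $n$. Apply Lemma \ref{lem:split} to \eqref{Z}. The gradient $\nabla\rho$ vanishes on $B_2$ and satisfies $|\nabla\rho|\le C\eta^{k-1}$. Hence $(|Z|+|p|)|\nabla\rho|$ is bounded in $L^2$, and
\begin{equation}\label{wtest}
\big|(\dot U,\rho^2\varphi)+(\rho Z,\rho\nabla\varphi)\big|\le C\|\rho\varphi\|,\qquad\varphi\in H^1_\sigma .
\end{equation}
Put $\alpha_0=\|\rho\tilde V\|_\T$ and $\alpha_1=\|\rho\nabla\tilde V\|_\T$. Since $\sup_s|V|$ vanishes at infinity, for every $\delta>0$ we have
\[
\big\|\rho\big(V\otimes V-\overline{V\otimes V}\big)\big\|_\T\le\delta\alpha_0+C_\delta .
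\]

Take $\varphi=\tilde V$ in \eqref{wtest} and integrate over a period. The first term drops out. The contribution of $\tilde V\otimes e_1$ is at most $C\alpha_0$ after an integration by parts. We obtain $\nu\alpha_1^2\le(\delta\alpha_0+C_\delta)\alpha_1+C\alpha_0$, and therefore
\[
\alpha_1\le C\delta\alpha_0+C_\delta .
\]
Next take for $\varphi$ the primitive of $\tilde V$ in time with mean zero. Integrating by parts in time and using Wirtinger's inequality, we get
\[
\alpha_0^2\le C(\alpha_0+\alpha_1)\alpha_1+C\alpha_0 .
\]
For small $\delta$ these two inequalities bound $\alpha_0$ and $\alpha_1$. Letting $n\to\infty$ shows $\eta^kZ\in L^2(\T\times\Omega)$.

The norms $\|Z^{(j)}\|$ decay faster than any power of $j$. By H\"older's inequality, $\sum_j\|\eta^{k'}Z^{(j)}\|<\infty$ for every $k'<k$. Since $k<1$ was arbitrary, this proves (ii). \qed

\begin{thebibliography}{99}\small

\bibitem{Alinhac} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, \emph{Invent. Math.} 145 (2001).

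\bibitem{vB} G. van Baalen, Downstream asymptotics in exterior domains: from stationary wakes to time periodic flows, arXiv:math-ph/0411015.

\bibitem{Babenko} K. I. Babenko, Periodic solutions of the problem of the flow of a viscous fluid around a body, \emph{Soviet Math. Dokl.} 25 (1982).

\bibitem{BSZ} M. Beck, B. Sandstede, K. Zumbrun, Nonlinear stability of time-periodic viscous shocks, \emph{Arch. Ration. Mech. Anal.} 196 (2010).

\bibitem{BD} W.-J. Beyn, C. D\"oding, Algebraic rates of stability for front-type modulated waves in Ginzburg Landau equations, arXiv:2404.08500.

\bibitem{BKSS} T. Brand, M. Kunze, G. Schneider, T. Seelbach, Hopf bifurcation and exchange of stability in diffusive media, \emph{Arch. Ration. Mech. Anal.} 171 (2004).

\bibitem{CR} M. G. Crandall, P. H. Rabinowitz, The Hopf bifurcation theorem in infinite dimensions, \emph{Arch. Ration. Mech. Anal.} 67 (1977).

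\bibitem{GaldiBook} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{GaldiHopf} G. P. Galdi, On bifurcating time-periodic flow of a Navier--Stokes liquid past a cylinder, \emph{Arch. Ration. Mech. Anal.} 222 (2016); arXiv:1506.02945.

\bibitem{GaldiSpring} G. P. Galdi, Mathematical analysis of flow-induced oscillations of a spring-mounted body in a Navier--Stokes liquid, arXiv:2207.02358.

\bibitem{Henry} D. Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.

\bibitem{HPS} M. W. Hirsch, C. C. Pugh, M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{Iooss} G. Iooss, Existence et stabilit\'e de la solution p\'eriodique secondaire intervenant dans les probl\`emes d'\'evolution du type Navier--Stokes, \emph{Arch. Ration. Mech. Anal.} 47 (1972).

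\bibitem{JS} D. D. Joseph, D. H. Sattinger, Bifurcating time periodic solutions and their stability, \emph{Arch. Ration. Mech. Anal.} 45 (1972).

\bibitem{Kato} T. Kato, Wave operators and similarity for some non-selfadjoint operators, \emph{Math. Ann.} 162 (1966).

\bibitem{Maekawa} Y. Maekawa, On stability of physically reasonable solutions to the two-dimensional Navier--Stokes equations, \emph{J. Inst. Math. Jussieu} 20 (2021).

\bibitem{MSU} A. Melcher, G. Schneider, H. Uecker, A Hopf-bifurcation theorem for the vorticity formulation of the Navier--Stokes equations in $\R^3$, \emph{Comm. Partial Differential Equations} 33 (2008).

\bibitem{Neustupa} J. Neustupa, A spectral criterion for stability of a steady viscous incompressible flow past an obstacle, \emph{J. Math. Fluid Mech.} 18 (2016).

\bibitem{PMB} M. Provansal, C. Mathis, L. Boyer, B\'enard--von K\'arm\'an instability: transient and forced regimes, \emph{J. Fluid Mech.} 182 (1987).

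\bibitem{SS} B. Sandstede, A. Scheel, Hopf bifurcation from viscous shock waves, \emph{SIAM J. Math. Anal.} 39 (2008).

\bibitem{SazonovHopf} L. I. Sazonov, The onset of auto-oscillations in a flow, \emph{Siberian Math. J.} 35 (1994).

\bibitem{SazonovLin} L. I. Sazonov, Justification of the linearization method in the flow problem, \emph{Izv. Ross. Akad. Nauk Ser. Mat.} 58 (1994).

\bibitem{SazonovPer} L. I. Sazonov, On the stability of periodic solutions of the Navier--Stokes system in a three-dimensional exterior domain, \emph{Izv. Math.} 67 (2003).

\bibitem{Schonbek} M. E. Schonbek, $L^2$ decay for weak solutions of the Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 88 (1985).

\bibitem{SL} D. Sipp, A. Lebedev, Global stability of base and mean flows: a general approach and its applications to cylinder and open cavity flows, \emph{J. Fluid Mech.} 593 (2007).

\bibitem{Yudovich} V. I. Yudovich, The onset of auto-oscillations in a fluid, \emph{J. Appl. Math. Mech.} 35 (1971).

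\end{thebibliography}

\end{document}
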